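\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Div}{\mathrm{Div}^{\dagger}_{\mathrm{rq}}}
\newcommand{\rM}{\mathcal{M}_{\mathrm{rq}}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\divmap}{\mathrm{div}}
\newcommand{\cyl}{\mathrm{cyl}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\cA}{\mathcal{A}}
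\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\qq}{\mathsf{q}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\smallmat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\begin{document}

\title{$p$-adic Borcherds products in arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The obstructions to lifting Kudla--Millson divisors to rigid meromorphic cocycles are shown to be the Fourier coefficients of a modular form, for rational quadratic spaces of every dimension $n\geq 3$ and every signature $(r,s)$. This yields $p$-adic Borcherds products in all signatures. For $n\geq 5$ the modular form is an Eisenstein series. If moreover $s$ is odd, it vanishes, and a non-zero multiple of every Kudla--Millson divisor lifts.
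\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Consider a non-degenerate rational quadratic space $(V,q)$ of dimension $n\geq 3$ and signature $(r,s)$ with $r\geq 1$, and put $\langle v,w\rangle=q(v+w)-q(v)-q(w)$. Choose an odd prime $p$ such that $V_p:=V\otimes\Q_p$ contains a self-dual lattice $\Lambda$. Choose also a $\Z[1/p]$-lattice $L\subseteq V$ with $q(L)\subseteq\Z[1/p]$, and write $\D=L^\#/L$ for its discriminant module. Finally, let
\[
\Gamma\subseteq\SO(L)
\]
be a $p$-arithmetic congruence subgroup which acts trivially on $\D$ and lies in the identity component of $\SO(V_\R)$.

\medskip
To these data Darmon, Gehrmann and Lipnowski \cite{DGL} attach a rigid analytic space $X_p$ and \emph{Kudla--Millson divisors} $\sD_{m,\beta}$, which are classes in the $s$-th cohomology of $\Gamma$ with values in divisors on $X_p$. Lifts of Kudla--Millson divisors to classes with values in meromorphic functions are called \emph{rigid meromorphic cocycles}. The obstruction to lifting $\sD_{m,\beta}$ is a class
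\[
[\sD_{m,\beta}]\in H^{s+1}(\Gamma,\cA^\times),
\]
where $\cA$ is the ring of analytic functions on $X_p$. It is asked in \cite[\S 3.1]{DGL} what modularity properties the generating series of these classes has.

Modularity is proved in \cite[\S 3.3]{DGL} for $s=0$ and $n\geq 4$, under additional hypotheses if $n=4$. The same section constructs cocycles in signatures $(3,1)$ and $(4,1)$, for indices $m$ whose Archimedean cycles are compact. The split ternary space was treated by Darmon and Vonk \cite{DV}, signature $(3,0)$ by Beneish, Darmon, Gehrmann and Roset \cite{BDGR}, and the norm form of an indefinite quaternion algebra by Sprehe \cite{Sp}. Gehrmann and Sprehe \cite{GS} ask whether rigid meromorphic cocycles form a group of infinite rank whenever $r\geq s$, under mild conditions on $\Gamma$. They prove this for anisotropic quaternary spaces that are split at $p$. In general signature, Gehrmann \cite{Ge} proves modularity in the related setting of an arithmetic group acting on the algebraic quadric, where no $p$-adic limit is taken.

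\medskip
The present paper proves modularity for all of the above data. Chapter \ref{sec:series} states the results. The generating series, completed by a constant term built from the Euler class, is a modular form of weight $n/2$ and level $\Gamma_0(p)$ (Theorem \ref{thm:modular}). Hence $p$-adic Borcherds products exist with no condition on the signature, on the splitting of $V_p$, or on the indices $m$ (Theorem \ref{thm:products}). For $n\geq 5$, cusp forms impose no condition at all: up to torsion there is at most one obstruction if $s$ is even, and none if $s$ is odd (Theorem \ref{thm:eisenstein}). The question of Gehrmann and Sprehe has an affirmative answer (Theorem \ref{thm:abundance}).

\medskip
Chapter \ref{sec:products} attaches meromorphic functions on $X_p$ to certain measures on $V_p$, by a variant of the multiplicative integral familiar from the $p$-adic upper half-plane. The lifting problem then becomes the problem of dividing a theta cocycle by $1-U$, where $U$ is the operator $U_{p^2}$ of \cite{DGL}.

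\medskip
Chapter \ref{sec:theta} studies the theta cocycle on chains that need not be closed. The failure of modularity is corrected by power series with \emph{integer} coefficients. To construct them, $V$ is enlarged by a definite space and cycles of dimension $s-1$ are pushed to the cusps through the Tits building. The device of enlarging $V$ goes back to Borcherds \cite{Bo1}; see also \cite{YZZ}. For related integrality results on mock modular forms, see \cite{LS}.

\medskip
Chapter \ref{sec:classical} gives an elementary proof of a classicality criterion for $p$-adic modular forms, in the spirit of Hida's control theorem and of \cite{Ka} and \cite{Ra}.

\medskip
Chapter \ref{sec:proofs} proves the theorems. The hardest part of the obstruction lies in $H^{s+1}(\Gamma,\Z_p^\times)$. Its logarithm is expressed through the first derivative of a $p$-adic family of theta series, an idea which is due to \cite{BDGR} in signature $(3,0)$.

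\medskip
The integer by which a divisor must be multiplied before it lifts is not made explicit. No converse theorem is claimed, and nothing is proved here about the conjectured algebraicity of special values.

\section{The generating series}\label{sec:series}

This chapter fixes notation, mostly that of \cite{DGL}, and states the main theorems.

\subsection{Kudla--Millson divisors}

\subsubsection{Definitions}
Let $X_\infty$ be the space of negative definite $s$-planes in $V_\R$ and let $\cE\to X_\infty$ be the tautological bundle. Orthogonal projection of $v\in V_\R$ defines a section $\sigma_v$ of $\cE$. If $q(v)>0$, its zero locus $\Delta_{v,\infty}$ has codimension $s$. If $v\neq 0$ and $q(v)\leq 0$, it has no zeros. We orient $\cE$ so that the intersection numbers of \cite{DGL} count the zeros of $\sigma_v$ with signs.

Let $Q$ be the quadric of isotropic lines in $V$. The space $X_p$ consists of those $[\xi]\in Q(\C_p)$ which are orthogonal to no point of $Q(\Q_p)$. For $v\in V$ with $q(v)>0$, let $\Delta_{v,p}\subseteq X_p$ be the divisor of $\langle\xi,v\rangle$. Write $\Div(X_p)$ for the group of locally finite sums of such divisors, and $\rM^\times$ for the group of meromorphic functions over $\Q_p$ whose divisor lies in it. For $m>0$ and $\beta\in\D$, the class $\sD_{m,\beta}\in H^s(\Gamma,\Div(X_p))$ is represented by
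\[
a\longmapsto\sum_{v\in\beta,\ q(v)=m}(a\cap\Delta_{v,\infty})\cdot\Delta_{v,p},
\]
where $a$ is an $s$-chain on $X_\infty$ whose boundary avoids every $\Delta_{v,\infty}$. Each compact subset of $V_p$ contains only finitely many vectors that contribute to this sum \cite[\S\S 2.2--2.4]{DGL}.

\subsubsection{The constant term}
Fix a non-zero isotropic vector $w_0\in V_p$. Let $\tM^\times$ be the group of homogeneous functions $f\cdot\langle\xi,w_0\rangle^j$ with $f\in\rM^\times$ and degree $j\in\Z$. It does not depend on $w_0$, and by \cite[\S 3.1]{DGL} the sequence
\begin{equation}\label{eq:exact}
0\longrightarrow\cA^\times\longrightarrow\tM^\times\xrightarrow{\ (\divmap,\,-\deg)\ }\Div(X_p)\oplus\Z\longrightarrow 0
\end{equation}
is exact. Its connecting homomorphism sends $(\sD_{m,\beta},0)$ to $[\sD_{m,\beta}]$. Define $[\sD_{0,0}]$ to be the image of $(0,e(\cE))$, where $e(\cE)\in H^s(\Gamma,\Z)$ is the equivariant Euler class, and put $[\sD_{0,\beta}]=0$ for $\beta\neq 0$. With $\qq^m=e^{2\pi im\tau}$ and $(\ee_\beta)$ the standard basis of $\Z[\D]$, set
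\[
Z_L:=\sum_{\beta\in\D}\ \sum_{m\in\Z_{(p)},\ m\geq 0}[\sD_{m,\beta}]\cdot\qq^m\,\ee_\beta.
\]

\subsection{Vector-valued modular forms}\label{sec:forms}

Put $k=n/2$ and $\eta=\mathrm{Im}(\tau)$. The slash operator of weight $k$ for the Weil representation $\rho_\D$ defines an action $F\mapsto F|\gamma$ of $\SL_2(\Z)$ on functions $F\colon\cH\to\C[\D]$; see \cite[\S 3.2]{DGL}. A function has \emph{level} $\sG$ if it is fixed by the group $\sG$. It has \emph{moderate growth} if it is $O(\eta^A+\eta^{-A})$ for some $A$. For functions of congruence level this means polynomial growth at every cusp. The space of holomorphic modular forms of level $\sG$ is denoted by $M_{k,\D}(\sG)$.

The proofs use an auxiliary level $\ell^b$, with $\ell\nmid 2p|\D|$ a prime and $b\geq 0$. Put
\[
\sG_a:=\Gamma(\ell^b)\cap\Gamma_0(p^a),\qquad N:=8\ell^b|\D|.
\]
All Fourier expansions below are in powers of $\qq^{1/N}$. Define
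\[
(UF)_\beta(\tau):=p^{-2}\sum_{i\bmod p^2}F_{p\beta}\Bigl(\frac{\tau+Ni}{p^2}\Bigr).
\]
The coefficient of $\qq^m\ee_\beta$ in $UF$ is the coefficient of $\qq^{p^2m}\ee_{p\beta}$ in $F$, evaluated at $\eta/p^2$ if it depends on $\eta$. This rule defines $U$ on formal series as well. Two standard facts will be used.
\begin{enumerate}[(M1)]
\item For $a\geq 1$ the operator $U$ is a Hecke operator on functions of level $\sG_a$. A sufficiently high power of it maps them to functions of level $\sG_1$.
\item The spaces of holomorphic and of weakly holomorphic forms of level $\sG_a$ have bases with integral Fourier coefficients. If a form has algebraic coefficients at $\infty$, then at every cusp its coefficients are algebraic with bounded denominators.
\end{enumerate}
For (M1) see \cite[\S 3.2]{DGL} and \cite{BSt}. The argument is a coset computation, which does not use holomorphy. For (M2) see \cite{Mc} and \cite[Chapters 3 and 6]{Sh1}. The auxiliary level affects neither argument, because the congruence conditions defining it are stable under conjugation by diagonal matrices.

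A \emph{functional} is a finite sum $c(F)=\sum c_{m,\beta}\,a_F(m,\beta)$ of Fourier coefficients, with $c_{m,\beta}\in\Z$ and $0\leq m\in\Z_{(p)}$. If $c$ involves only indices $m>0$, put $\sD_c:=\sum c_{m,\beta}\,\sD_{m,\beta}$.

\subsection{Main theorems}
The four theorems below are proved in Chapter \ref{sec:proofs}.

\subsubsection{Modularity in all signatures}

\begin{theorem}\label{thm:modular}
For every homomorphism $\psi\colon H^{s+1}(\Gamma,\cA^\times)\to\C$, the series $\psi(Z_L)$ belongs to $M_{n/2,\D}(\Gamma_0(p))$ and is fixed by $U$. Moreover, there is an integer $\kappa\geq 1$ which kills every torsion element of the group generated by the coefficients of $Z_L$.
\end{theorem}

\begin{theorem}\label{thm:products}
Let $c$ be a functional involving only indices $m>0$. Suppose that $c(F)=0$ for every $F\in M_{n/2,\D}(\Gamma_0(p))$ with $UF=F$. Then there is a rigid meromorphic cocycle $J\in H^s(\Gamma,\rM^\times)$ with
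\[
\divmap_\ast(J)=\kappa\cdot\sD_c.
\]
\end{theorem}

\subsubsection{Five or more variables}

\begin{theorem}\label{thm:eisenstein}
Assume that $n\geq 5$.
\begin{enumerate}[(a)]
\item If $s$ is odd, then $\kappa\cdot\sD_{m,\beta}$ is the divisor of a rigid meromorphic cocycle for all $m>0$ and $\beta\in\D$.
\item If $s$ is even, there is a unique $E\in M_{n/2,\D}(\Gamma_0(p))$ with $UE=E$ and constant term $\ee_0$. It is an Eisenstein series with rational coefficients, and
\[
Z_L=[\sD_{0,0}]\cdot E
\]
as series with coefficients in $H^{s+1}(\Gamma,\cA^\times)\otimes\Q$. In particular, $\kappa\cdot\sD_c$ is the divisor of a rigid meromorphic cocycle as soon as $c(E)=0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The divisors $\sD_{m,\Phi}$ attached in \cite{DGL} to general Schwartz functions become combinations of the $\sD_{m,\beta}$ after shrinking $L$ and passing to a subgroup of finite index. Restriction to such a subgroup has torsion kernel. So in case (a) a non-zero multiple of every Kudla--Millson divisor lifts.
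\end{remark}

\subsubsection{Abundance}

\begin{theorem}\label{thm:abundance}
Assume that $r\geq s$. If $s$ is odd, assume also that $2\D\neq 0$. Then the divisors of the rigid meromorphic cocycles for $\Gamma$ form a group of infinite rank.
\end{theorem}

The condition on $\D$ reflects the relation $\sD_{m,-\beta}=(-1)^s\sD_{m,\beta}$. It can always be met by shrinking $L$ and $\Gamma$.

\section{Measures and $p$-adic products}\label{sec:products}

This chapter describes the local objects at $p$ from which the Borcherds products are built.

\subsection{Schwartz functions}

Let $\cS$ be the group of locally constant, compactly supported functions $\varphi\colon V_p\to\Z$ that vanish outside $\{v\mid q(v)\in\Z_p\}$. The operators
\[
(U\varphi)(v)=\varphi(pv)\cdot\one_{\Z_p}(q(v)),\qquad([u]\varphi)(v)=\varphi(uv)\quad(u\in\Z_p^\times)
\]
commute with each other and with $\SO(V_p)$. Let $\cS^0\subseteq\cS$ be the subgroup of $\Z_p^\times$-invariants, and put $\overline\cS=\cS/(1-U)\cS$ and $\overline\cS{}^0=\cS^0/(1-U)\cS^0$. Spaces $C^\infty$ and $C_c^\infty$ of locally constant functions always have integer values.

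\begin{lemma}\label{lem:schwartz}
The operator $1-U$ is injective on $\cS$. The map $\overline\cS{}^0\to\overline\cS$ is injective, and both $\overline\cS{}^0$ and $\overline\cS/\overline\cS{}^0$ are free abelian groups. There is an exact sequence of $\SO(V_p)$-modules
\[
0\longrightarrow C^\infty(Q(\Q_p))/\Z\longrightarrow\overline\cS{}^0\longrightarrow\Z\longrightarrow 0.
\]
\end{lemma}

\begin{proof}
Let $C\subseteq V_p$ be the set of non-zero isotropic vectors, and let $\cS'\subseteq\cS$ consist of the functions vanishing on $C\cup\{0\}$. Then $\cS$ has a filtration with graded pieces $\cS'$, $C_c^\infty(C)$ and $\Z$. On the support of an element of $\cS'$ the function $|q|$ is bounded away from zero. Hence $U$ is locally nilpotent on $\cS'$, and $1-U$ is bijective there. On $C_c^\infty(C)$ the operator $1-U$ is injective, and summation over $p^\Z$ identifies its cokernel with $C^\infty(C/p^\Z)$. On $\Z$ it is zero. The connecting map of the snake lemma sends $1\in\Z$ to the class of $(1-U)\one_\Lambda$, which is the constant function $-1$.

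Thus $1-U$ is injective and $\overline\cS$ is an extension of $\Z$ by $C^\infty(C/p^\Z)/\Z$. The same argument applies to $\cS^0$. The remaining claims follow because $C/p^\Z$ is isomorphic to $Q(\Q_p)\times\Z_p^\times$ as a $\Z_p^\times$-space.
\end{proof}

\subsection{A finiteness property}

The next proof uses a resolution of a kind that is well known for principal series; compare \cite{KS}.

\begin{lemma}\label{lem:finite}
The groups $H_i(\Gamma,\overline\cS{}^0)$ are finitely generated.
\end{lemma}

\begin{proof}
Arithmetic and $p$-arithmetic subgroups of $\SO(V)$ have finitely generated integral homology \cite{BS}. By Lemma \ref{lem:schwartz} it suffices to treat $C^\infty(Q(\Q_p))=C^\infty(G/P)$, where $G=\SO(V_p)$ and $P$ is the stabiliser of an isotropic line. Write $P=(\Q_p^\times\times H)N^+$, with $H$ a special orthogonal group in $n-2$ variables, and let $N^-$ be the opposite unipotent group. Induce the chain complex of the subdivided, enlarged Bruhat--Tits building of $H$ from $P$ to $G$. This gives a finite resolution of $C^\infty(G/P)$ by finite sums of modules
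\[
I_K=C_c^\infty\bigl(G/(\Q_p^\times\times K)N^+\bigr),\qquad K\subseteq H\text{ compact open}.
\]

Put $K_0=\Z_p^\times\times K$, and let $t\in\Q_p^\times\subseteq P$ be the one of $p^{\pm 1}$ that contracts $N^-$. Choose a compact open subgroup with an Iwahori factorisation $J=N_0^-K_0N_0^+$, and put $N_i^\pm=t^iN_0^\pm t^{-i}$. For $i\geq j\geq 0$ let
\[
J_{i,j}=t^iJt^{-i}\cap t^jJt^{-j}=N_i^-K_0N_j^+.
\]
The modules $C_c^\infty(G/J_{i,j})$ form a direct system, under pullback in $i$ and summation over fibres in $j$. Passing to the limit first in $i$ and then in $j$ gives $C_c^\infty(G/K_0N^+)$. The diagonal terms are cofinal, and right translation identifies each of them with $\Z[G/J]$. So $C_c^\infty(G/K_0N^+)$ is the direct limit of $\Z[G/J]$ along a single endomorphism $T$, which induces translation by $t^{\pm 1}$ on the limit.

On the limit, $1-T$ is injective with cokernel $I_K$. Inverting $T$ changes neither the kernel nor the cokernel of $1-T$. We obtain an exact sequence
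\[
0\longrightarrow\Z[G/J]\xrightarrow{\ 1-T\ }\Z[G/J]\longrightarrow I_K\longrightarrow 0.
\]
As $\Gamma$ has finitely many orbits on $G/J$, with arithmetic stabilisers, Shapiro's lemma concludes the proof.
\end{proof}

\subsection{Products attached to measures}

An element $\mu\in\Hom(\cS,\Z)$ is an integer-valued measure on $\{v\mid q(v)\in\Z_p\}$. Call it \emph{quadratic} if
\[
\mu\circ(1-U)=n_0\delta_0+\sum_{v\in V,\ q(v)>0}n_v\delta_v,
\]
where $q$ takes finitely many values on $\{v\mid n_v\neq 0\}$ and this set has finite intersection with every compact subset of $V_p$. Since $U$ is locally nilpotent on $\cS'$, one then has
\begin{equation}\label{eq:offcone}
\mu=\sum_{v\neq 0}\sum_{j\geq 0}n_v\,\delta_{p^jv}\qquad\text{on }\{q\neq 0\}.
\end{equation}
Choose $\varphi\in\cS$ with $\varphi(0)=1$ and define
\[
\Pi(\mu)(\xi):=p^{\mu(U\varphi)}\cdot\prod_{v\neq 0}\langle\xi,v\rangle^{n_v\varphi(v)}\cdot\int^{\times}\langle\xi,v\rangle^{(U\varphi-\varphi)(v)}\,d\mu(v).
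\]
The last factor is a multiplicative integral, that is, a limit of Riemann products. In what follows, $A^\wedge$ denotes the $p$-adic completion of an abelian group $A$.

\begin{proposition}\label{prop:product}
\begin{enumerate}[(a)]
\item The function $\Pi(\mu)$ belongs to $\tM^\times$. It has divisor $\sum_{v\neq 0}n_v\Delta_{v,p}$ and degree $-n_0$.
\item It is independent of $\varphi$. Hence $\Pi$ is a $\Gamma$-equivariant homomorphism.
\item There is an element $\lambda\in\cS^\wedge$ with
\begin{equation}\label{eq:lambda}
([u]-1)\lambda=\log(u)\cdot(U-1)\one_\Lambda\qquad(u\in\Z_p^\times)
\end{equation}
and the following property. If $\mu$ vanishes on $\cS^0+(1-U)\cS$, then $\Pi(\mu)$ is a constant in $\Z_p^\times$ and $\log\Pi(\mu)=\mu(\lambda)$. The image of $\lambda$ in $(\overline\cS/\overline\cS{}^0)^\wedge$ is $\Gamma$-invariant.
\end{enumerate}
\end{proposition}

\begin{proof}
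(a) The support $K$ of $U\varphi-\varphi$ is compact and does not contain $0$. Fix an affinoid in $X_p$ and normalise $\xi$ by $\langle\xi,w_0\rangle=1$. Then $v\mapsto\langle\xi,v\rangle$ is a continuous map from $V_p$ to the affinoid algebra, and it sends non-zero isotropic vectors to units. For small $\varepsilon$ it therefore sends $K'=\{v\in K\mid|q(v)|\leq\varepsilon\}$ to units. Since $\mu$ is integer-valued, the Riemann products over $K'$ converge to a unit. The integral over $K\smallsetminus K'$ is a finite product by \eqref{eq:offcone}. A vector $v$ thus contributes $\Delta_{v,p}$ with multiplicity
\[
n_v\varphi(v)+n_v\sum_{j\geq 0}\bigl(\varphi(p^{j+1}v)-\varphi(p^jv)\bigr)=n_v.
\]
The degree is $\sum_{v\neq 0}n_v\varphi(v)-\mu((1-U)\varphi)=-n_0$.

(b) The defining expression is multiplicative in $\varphi$, so we must show that it equals $1$ when $\varphi(0)=0$. Partition the support of $\varphi$ into small compact open sets $O$ with sample points $v_O$, and use $p^{-1}v_O$ as sample point for $U\one_O$. The expression is the limit of the products of the $\varphi(v_O)$-th powers of
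\[
\bigl(p\,\langle\xi,p^{-1}v_O\rangle\bigr)^{\mu(U\one_O)}\cdot\langle\xi,v_O\rangle^{\mu((1-U)\one_O)-\mu(\one_O)}=1.
\]

(c) Take $\varphi=\one_\Lambda$. Then $U\varphi-\varphi=\one_K$ for a $\Z_p^\times$-stable set $K\subseteq p^{-1}\Lambda\smallsetminus\Lambda$. Fix a basis of $\Lambda$, and for $v\in K$ let $\chi(v)$ be the first coordinate of $pv$ that is a unit. This function is continuous and satisfies $\chi(uv)=u\chi(v)$, so $\lambda:=\one_K\log\chi$ satisfies \eqref{eq:lambda}. The function $\langle\xi,v\rangle/\chi(v)$ is $\Z_p^\times$-invariant in $v$. For $\mu$ as in the statement its multiplicative integral is therefore $1$, and $\Pi(\mu)=\int_K^\times\chi\,d\mu$. Finally, (b) gives $\mu(\gamma\lambda)=\mu(\lambda)$ for $\gamma\in\Gamma$. These $\mu$ separate the elements of $(\overline\cS/\overline\cS{}^0)^\wedge$, because $\overline\cS/\overline\cS{}^0$ is free.
\end{proof}

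\section{Theta integrals over chains}\label{sec:theta}

This chapter compares the series of intersection numbers of a chain with its modular completion. Throughout, $\Gamma$ is assumed to be torsion-free.

\subsection{The theta cocycle}

\subsubsection{Chains}
By \cite{BS}, the group $\Gamma$ acts freely on a contractible simplicial complex $B$ with finitely many orbits of simplices. After a barycentric subdivision, the vertices of each simplex are ordered invariantly. The chain complex $(P_\bullet,d)$ of $B$ is a finite free resolution of $\Z$. Put
\[
\cC_\bullet=P_\bullet\otimes_\Gamma\cS,
\]
and define $\cC^0_\bullet$, $\overline\cC_\bullet$ and $\overline\cC{}^0_\bullet$ in the same way. Each term is a finite direct sum of copies of the coefficient module.

Choose an equivariant map $\phi\colon B\to X_\infty$ which is smooth on each simplex, and for which the image of the $(s-1)$-skeleton avoids $\Delta_{v,\infty}$ for all $v\in V$ with $q(v)>0$. Such a map is built skeleton by skeleton, using Sard's theorem to avoid countably many submanifolds of codimension $s$.

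\subsubsection{The Kudla--Millson form}
Let $W=\Q^{2s+3}$ with $q(u)=\frac12\sum u_i^2$, and let $\Gamma$ act on $V':=V\oplus W$ through the first summand. The symmetric space $X'_\infty$ of $V'$ contains $X_\infty$. We keep the notation $\cE$ and $\sigma_v$ on $X'_\infty$, and note that $\sigma_{v+u}=\sigma_v$ over $X_\infty$ for $u\in W$. Put $|e|^2=-\langle e,e\rangle$ for $e\in\cE$. The majorant at $Z\in X'_\infty$ is
\[
(v,v)_Z=2q(v)+2|\sigma_v(Z)|^2.
\]

Let $\Omega$ be the Mathai--Quillen form on the total space of $\cE$. It is a closed $s$-form, invariant under the identity component of $\SO(V'_\R)$, with integral $1$ on each fibre. It is $e^{-2\pi|e|^2}$ times a form that is polynomial along the fibres. By \cite{Br}, the form $e^{-2\pi q(v)}\sigma_v^\ast\Omega$ is a constant multiple of the Kudla--Millson form. Hence, by \cite{KM}, for a Schwartz function $\Phi$ on the finite adelic points of $V'$ the differential form
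\begin{equation}\label{eq:thetaform}
\theta_\Phi(\tau)=\sum_{v\in V'}\Phi(v)\cdot\sigma_{\sqrt\eta\,v}^\ast\Omega\cdot\qq^{q(v)}
\end{equation}
transforms under $\Mp_2(\Z)$ with weight $\frac12\dim V'$, through the Weil representation on $\Phi$. The same holds with $V$ in place of $V'$. In the invariant metric, the $v$-th term is bounded at $Z$ by $e^{-\pi\eta(v,v)_Z}$ times a polynomial in $\eta(v,v)_Z$.

\subsubsection{Thom cochains}
We use normalised singular cochains on $\cE\times B$, defined on the simplices whose first component is smooth. Choose a $\Gamma$-invariant integral Thom cocycle $T$ that vanishes on simplices missing the zero section.

Let $\iota$ be contraction with the radial vector field of $\cE$, and let $m_t$ be fibrewise multiplication by $t$. Away from the zero section,
\[
\Upsilon_0=-\int_1^\infty m_t^\ast(\iota\Omega)\,\frac{dt}{t}
\]
is an invariant primitive of $\Omega$ with Gaussian decay. Let $\varrho$ be a smooth function of $|e|$ which is $0$ near $0$ and $1$ for $|e|\geq 1$. Then $\Omega-d(\varrho\Upsilon_0)$ is a Thom form supported in $|e|\leq 1$. By the Thom isomorphism it is cohomologous to $T$ relative to $|e|>1$. So there is a $\Gamma$-invariant real cochain $\Upsilon$ with
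\begin{equation}\label{eq:thom}
\Omega=T+d\Upsilon,
\end{equation}
which is given by integration of $\Upsilon_0$ on simplices contained in $|e|>1$. If $s=0$, take $\Omega=T=1$ and $\Upsilon=0$.

\subsubsection{The cocycle and its completion}
For a simplex $a$ of $B$, let $\sigma_v(a)$ be its image under $(\sigma_v\circ\phi,\mathrm{id})\colon B\to\cE\times B$. Write $\ee_v$ for $\ee_{v+L}$. Define maps $\Theta$ and $\widehat\Theta$ on $\cC_s$, and a map $R$ on $\cC_{s-1}$, by
\begin{align*}
\Theta(a\otimes\varphi)&=\sum_{v\in L^\#}\varphi(v)\,T(\sigma_v(a))\,\qq^{q(v)}\ee_v,\\
\widehat\Theta(a\otimes\varphi)&=\sum_{v\in L^\#}\varphi(v)\,\Omega(\sigma_{\sqrt\eta\,v}(a))\,\qq^{q(v)}\ee_v,\\
R(a\otimes\varphi)&=\sum_{v\in L^\#}\varphi(v)\,\Upsilon(\sigma_{\sqrt\eta\,v}(a))\,\qq^{q(v)}\ee_v.
\end{align*}
The integer $T(\sigma_v(a))$ equals $\phi(a)\cap\Delta_{v,\infty}$ if $q(v)>0$, and it vanishes for all other $v\neq 0$. For $v=0$ it is a cocycle representing $e(\cE)$. In particular it is unchanged by positive scaling of $v$, and $\Theta$ takes values in $\Z[\D][[\qq^{1/N}]]$.

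We regard the values of $R$ as formal Fourier series with coefficients depending on $\eta$. Each coefficient converges absolutely, and so does the sum of all terms with $q(v)\leq 0$. Indeed, when $q(v)$ is bounded above, all but finitely many of the simplices involved lie in $|e|>1$. The definitions and \eqref{eq:thom} give
\begin{equation}\label{eq:relations}
\widehat\Theta=\Theta+R\circ d,\qquad\Theta\circ d=0,\qquad\Theta U=U\Theta,\qquad RU=UR.
\end{equation}

For $y\in\cC_s$ the function $\widehat\Theta(y)$ is smooth and of moderate growth. Write $d_\gamma$ for the lower right entry of a matrix $\gamma$. For $a$ large enough,
\begin{equation}\label{eq:diamond}
\widehat\Theta(y)|\gamma=\widehat\Theta([d_\gamma]y)\qquad(\gamma\in\Gamma_0(p^a)).
\end{equation}
To see this, recall that $\gamma\in\Gamma_0(p^{2t})$ acts in the Weil representation of $p^{-t}\Lambda/p^t\Lambda$ by $\ee_v\mapsto\ee_{d_\gamma v}$ whenever $q(v)\in\Z_p$; see \cite[\S 3.2]{DGL}.

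The next proposition is the main result of this chapter.

\begin{proposition}\label{prop:primitive}
Let $\ell\nmid 2p|\D|$ be a prime. There are an integer $b\geq 1$ and a homomorphism
\[
h\colon\ker(d\colon\cC_{s-1}\to\cC_{s-2})\longrightarrow\Z[\D]((\qq^{1/N}))
\]
such that, for every cycle $x$, the following statements hold.
\begin{enumerate}[(a)]
\item The series $h(x)+R(x)$ is the Fourier expansion of a smooth function $\widehat h(x)$ on $\cH$.
\item For $a$ large enough and all $\gamma\in\sG_a$ one has $\widehat h(x)|\gamma=\widehat h([d_\gamma]x)$.
\item The function $\widehat h(x)$ grows at most exponentially at the cusps, and $\partial_{\bar\tau}\widehat h(x)$ has moderate growth.
\end{enumerate}
\end{proposition}

There is nothing to prove for $s=0$. We assume $s\geq 1$ for the rest of the chapter.

\subsection{A subcomplex of the Tits building}

By Meyer's theorem, $V'$ has Witt index $s$. The flags of non-zero totally isotropic subspaces of $V'$ form a spherical building of dimension $s-1$. Let $\cT$ be the $\Gamma$-stable subcomplex of flags with no member contained in $V$.

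\begin{lemma}\label{lem:building}
The complex $\cT$ is non-empty and $(s-2)$-connected.
\end{lemma}

\begin{proof}
An apartment containing a chamber $D_1\subset\dots\subset D_s$ is given by mutually orthogonal hyperbolic pairs $(e_i,f_i)$, with $D_i$ spanned by $e_1,\dots,e_i$. Let $V_0$ be the orthogonal complement of these pairs. Any single $f_i$ may be replaced by $f_i+v-q(v)e_i$ with $v\in V_0$. These vectors do not all lie in $V$, because $\dim V_0=n+3$. In particular $\cT$ is non-empty. If $D_1\not\subseteq V$, any single $e_i$ with $i>1$ can also be moved out of $V$: replace $(e_i,f_1)$ by $(e_i+te_1,f_1-tf_i)$ for a suitable $t\in\Q$.

The apartments containing the given chamber correspond to the chambers opposite to it, and these form a dense open subset of the flag variety. If $D_1\not\subseteq V$, each of the conditions $e_i\notin V$ and $f_i\notin V$ is Zariski open and non-empty. When all of them hold, the apartment lies in $\cT$.

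Now let $K\subseteq\cT$ be a finite subcomplex of dimension at most $s-2$. Every simplex of $K$ is a face of a chamber with $D_1\not\subseteq V$. The flag variety is irreducible and its rational points are dense. So there is one chamber $F$ such that every simplex of $K$ lies, together with $F$, in an apartment contained in $\cT$. We conclude as in the Solomon--Tits theorem. The points antipodal to the barycentre of $F$ are interior points of chambers, so none of them lies in $K$. The geodesics from $K$ to that barycentre are therefore unique and vary continuously. They stay in the chosen apartments, so they contract $K$ inside $\cT$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:primitive}}

\subsubsection{Cylinders}
By Lemma \ref{lem:building} there is an equivariant map from the $(s-1)$-skeleton of $B$ to $\cT$. Let $\psi_D$ be its barycentric coordinates. Replacing them by an equivariant partition of unity subordinate to the sets $\{\psi_D>0\}$, we may assume that they are smooth on each simplex. Only finitely many $\psi_D$ are non-zero on a given simplex. For each $D$ that occurs choose a vector $w_D\in D\smallsetminus V$, in such a way that the $w_D$ lie in finitely many $\Gamma$-orbits.

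For $Z\in X'_\infty$, the space $D_\R$ is the graph of a length-preserving map from a subspace of $Z$ to $Z^\perp$. Let $A_{Z,D}\colon Z\to Z^\perp$ be its extension by zero on the orthogonal complement of that subspace. For a point $z$ of the $(s-1)$-skeleton and $0\leq t<1$, put
\[
A_z=\sum_D\psi_D(z)\,A_{\phi(z),D},\qquad Z(z,t)=\text{graph of }tA_z.
\]
The map $A_z$ has norm at most $1$, so $Z(z,t)\in X'_\infty$. The assignment is $\Gamma$-equivariant and $Z(z,0)=\phi(z)$. The graph of $A_z$ contains the smallest $D$ with $\psi_D(z)\neq 0$.

For a simplex $a$ of dimension at most $s-1$, let $\cyl(a)$ be the locally finite chain $a\times[0,1)$, triangulated by standard prisms and oriented so that
\[
d\,\cyl(a)=a-\cyl(da).
\]
It maps to $X'_\infty\times B$ by $(z,t)\mapsto(Z(z,t),z)$.

\subsubsection{A Schwartz function on $W$}
For $\alpha=\ell^{-j}$ with $j\geq 1$, let $\Phi_\alpha$ be the function on $\Q$ that takes the value $(-1)^i$ at $i+\frac12+\alpha$ for $i\in\Z$, and vanishes elsewhere. By the triple product formula its theta series is
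\[
\qq^{(1/2+\alpha)^2/2}\prod_{i\geq 1}(1-\qq^i)(1-\qq^{i+\alpha})(1-\qq^{i-1-\alpha}).
\]
By the transformation law of Jacobi's theta function with characteristics, the line spanned by $\Phi_\alpha$ is stable under the preimage of $\Gamma(\ell^{2j})$ in $\Mp_2(\Z)$.

Put $\Phi_W=\Phi_\alpha\otimes\Phi_{\alpha^2}\otimes\dots\otimes\Phi_{\alpha^{2s+3}}$ and $b=2j(2s+3)$. The theta series $\vartheta$ of $\Phi_W$ has no zeros on $\cH$ and is a unit in $\Z((\qq^{1/N}))$. We take $j$ so large that
\begin{equation}\label{eq:good}
\langle v+u,w_D\rangle\neq 0\qquad\text{for all }D,\text{ all }v\in L^\#\text{ and all }u\text{ with }\Phi_W(u)\neq 0.
\end{equation}
This is possible for the following reason. The condition is $\Gamma$-invariant, so only finitely many $w_D$ need to be considered. Each has a non-zero coordinate in $W$. For large $j$, the contribution of its last such coordinate to \eqref{eq:good} is $\ell$-adically larger than all other contributions.

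\subsubsection{Convergence}
Fix a simplex $a$ of dimension at most $s-1$, a function $\varphi\in\cS$, and a norm $\|\cdot\|$ on $V'_\R$. We claim that
\begin{equation}\label{eq:estimate}
(v',v')_{Z(z,t)}\gg(1-t)^{-1}+(1-t)\|v'\|^2,
\end{equation}
uniformly for $z\in a$ and $v'=v+u$ with $v\in L^\#$ and $\varphi(v)\Phi_W(u)\neq 0$.

The majorants at $Z(z,t)$ and $\phi(z)$ differ by a factor of at most $(1+t)/(1-t)$, which accounts for the second term. For the first, let $w=w_D$ lie in the graph of $A=A_z$, and write $w=w_-+w_+$ with $w_-\in\phi(z)$ and $w_+=Aw_-$. These two vectors have the same length and $A$ has norm at most $1$, so $A^\ast w_+=w_-$. For $e\in\phi(z)$ it follows that
\[
|\langle w,e+tAe\rangle|\leq(1-t)\,|w_-|\,|e|,\qquad|e+tAe|^2\geq(1-t^2)\,|e|^2.
\]
Hence $(w,w)_{Z(z,t)}\leq 2(1-t)|w_-|^2$. The vectors $v'$ lie in a $\Z$-lattice, so \eqref{eq:good} bounds $|\langle v',w\rangle|$ away from zero. The inequality $\langle v',w\rangle^2\leq(v',v')_Z(w,w)_Z$ now proves \eqref{eq:estimate}.

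For a cycle $x=\sum a_i\otimes\varphi_i\in\cC_{s-1}$, define
\[
\widehat h(x):=\frac{1}{\vartheta}\sum_i\sum_{\beta\in\D}\Bigl(\int_{\cyl(a_i)}\theta_{\varphi_i\otimes\one_\beta\otimes\Phi_W}\Bigr)\ee_\beta.
\]
The derivatives of $Z(z,t)$, measured in the invariant metric, grow polynomially in $(1-t)^{-1}$. By \eqref{eq:estimate}, the sum \eqref{eq:thetaform} and the integral converge absolutely together, as do their derivatives in $\tau$, and $\vartheta\cdot\widehat h(x)$ has moderate growth. This proves the first half of (c). Part (b) follows like \eqref{eq:diamond}, because the multiplier by which $\gamma$ acts on $\Phi_W$ cancels against that of $\vartheta$.

By Cartan's formula, $\partial_{\bar\tau}\theta_\Phi$ is the exterior derivative of the series obtained from \eqref{eq:thetaform} on replacing $\Omega$ by $\frac{i}{4\eta}\iota\Omega$. Apply Stokes' theorem. The end $t\to 1$ contributes nothing by \eqref{eq:estimate}, and the terms $\cyl(da_i)$ cancel because $dx=0$. Over $X_\infty$ the series is $\vartheta$ times the corresponding series for $V$. So $\partial_{\bar\tau}\widehat h(x)$ is the integral of a theta series for $V$ over a compact chain, and it has moderate growth.

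\subsubsection{The Fourier expansion}
Fix $m$ and $\eta$. By \eqref{eq:estimate}, among all simplices of all the chains $\sigma_{\sqrt\eta\,v'}(\cyl(a_i))$ with $q(v')=m$, only finitely many meet $|e|\leq 1$. For $v'=v+u$, equation \eqref{eq:thom} gives
\[
\Omega\bigl(\sigma_{\sqrt\eta\,v'}\cyl(a)\bigr)=T\bigl(\sigma_{\sqrt\eta\,v'}\cyl(a)\bigr)+\Upsilon\bigl(\sigma_{\sqrt\eta\,v}(a)\bigr)-\Upsilon\bigl(\sigma_{\sqrt\eta\,v'}\cyl(da)\bigr).
\]
Multiply by $\varphi_i(v)\Phi_W(u)\,\ee_v$, with $a=a_i$, and sum over $i$ and over the $v'$ with $q(v')=m$. All three sums converge absolutely. The third vanishes because $dx=0$. The second is the $m$-th coefficient of $\vartheta\cdot R(x)$.

The first is a finite sum with values in $\Z[\D]$, and it vanishes for $m\leq 0$. It does not depend on $\eta$. Indeed, $T$ is a cocycle and $dx=0$, so changing $\eta$ alters it only by the values of $T$ on the radial prisms over the simplices $\sigma_v(a_i)$. These prisms miss the zero section if $v\neq 0$, and they are degenerate if $v=0$.

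Thus $\vartheta\cdot\widehat h(x)=h'(x)+\vartheta\cdot R(x)$ with $h'(x)\in\Z[\D][[\qq^{1/N}]]$. For fixed $\eta$, the formal series whose part with $m\leq 0$ converges absolutely form a module over the ring of Laurent series that converge on $\cH$. We may therefore divide by $\vartheta$, and (a) holds with $h(x):=h'(x)/\vartheta$. \qed

\section{A classicality criterion}\label{sec:classical}

This chapter concerns modular forms only. Fix $\ell^b$ and put $M:=M_{k,\D}(\sG_1)$. Let $M^!$ be the space of weakly holomorphic forms of level $\Gamma(\ell^b)\cap\Gamma_1(p^a)$ for some $a$. The group $\Z_p^\times$ acts on $M^!$ by the diamond operators, which satisfy $[d_\gamma]G=G|\gamma$ for $\gamma\in\sG_a$. Let $M^!_0$ be the subspace of invariants. It consists of the forms of level $\sG_a$ for some $a$.

\subsection{The operator $U$ at the cusps}

Call a cusp $x/y$, written in lowest terms, \emph{multiplicative} if $p\mid y$ and \emph{\'etale} otherwise. In the next lemma, $|_k$ is the scalar slash operator.

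\begin{lemma}\label{lem:cusps}
Let $G$ be weakly holomorphic of level $\sG_1$.
\begin{enumerate}[(a)]
\item For large $j$ the form $U^jG$ is holomorphic at the multiplicative cusps.
\item Suppose that $G$ is holomorphic (respectively, vanishes) at the multiplicative cusps, and let $\gamma\infty$ be \'etale. For every $j$ and $\beta$ there are a root of unity $\zeta$ and an element $\gamma'\in\SL_2(\Z)$ such that
\[
\bigl((U^jG)_\beta|_k\gamma\bigr)(\tau)-\zeta\,p^{j(n-2)}\bigl(G_{p^j\beta}|_k\gamma'\bigr)(p^{2j}\tau)
\]
is bounded (respectively, tends to zero) as $\eta\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma\infty=x/y$. Write $\smallmat{1}{Ni}{0}{p^{2j}}\gamma=\gamma_i\smallmat{A_i}{B_i}{0}{D_i}$ with $\gamma_i\in\SL_2(\Z)$. Here $A_i=\gcd(x+Niy,p^{2j})$ and $A_iD_i=p^{2j}$, and the cusp $\gamma_i\infty$ has denominator $D_iy$. For suitable roots of unity $\zeta_i$,
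\[
\bigl((U^jG)_\beta|_k\gamma\bigr)(\tau)=p^{-2j}\sum_{i\bmod p^{2j}}\zeta_i\,A_i^k\,\bigl(G_{p^j\beta}|_k\gamma_i\bigr)\Bigl(\frac{A_i\tau+B_i}{D_i}\Bigr).
\]
If $p\mid y$, all $A_i$ equal $1$. The order of the pole is then $O(p^{-2j})$ and lies in $\frac1N\Z$, which proves (a). If $p\nmid y$, exactly one $i$ has $D_i=1$, and for this $i$ we may take $B_i=0$. All other cusps $\gamma_i\infty$ are multiplicative, which proves (b).
\end{proof}

\subsection{The criterion}

\begin{proposition}\label{prop:classical}
Let $c$ be a functional that vanishes on $M$, and let $F\in\Z_p[\D][[\qq^{1/N}]]\otimes\Q$. Assume that:
\begin{enumerate}[(i)]
\item $(1-U)F$ is a $\Q_p$-linear combination of forms in $M$ with rational coefficients;
\item for every $t\geq 1$ there is a form $G\in M^!$ such that all the forms $[u]G$, $u\in\Z_p^\times$, have rational coefficients and are congruent to $F$ modulo $p^t$.
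\end{enumerate}
Then $c(F)=0$.
\end{proposition}

\begin{proof}
We first show that $G$ may be taken in $M^!_0$. Let $p^a$ be its level at $p$. For $u\in(\Z/p^a\Z)^\times/\{\pm 1\}$ put
\[
\wp_u(\tau)=(2\pi i)^{-2}\,\wp(u\tau;\,\Z+\Z p^a\tau).
\]
These are scalar forms of weight $2$ on $\Gamma_1(p^a)$, permuted simply transitively by $(\Z/p^a\Z)^\times/\{\pm 1\}$ through the diamond operators. For $0<u<p^a/2$ one has $\wp_u\in\frac1{12}+\qq^u+\qq^{u+1}\Z[[\qq]]$. For $u\neq u'$, the difference $\wp_u-\wp_{u'}$ is therefore a unit in $\Z((\qq))$, and it has no zeros on $\cH$. With $E_2=1-24\qq-\cdots$, the form
\[
\wp_0(\tau):=\frac{pE_2(p\tau)-E_2(\tau)}{12(p-1)}\in\tfrac1{12}+\Z_{(p)}[[\qq]]
\]
has weight $2$ on $\Gamma_0(p)$. The modular functions
\[
\epsilon_u=\prod_{u'\neq u}\frac{\wp_0-\wp_{u'}}{\wp_u-\wp_{u'}},\qquad u'\in(\Z/p^a\Z)^\times/\{\pm 1\},
\]
are holomorphic on $\cH$ and have $p$-integral expansions. Their sum is $1$ by Lagrange interpolation. Hence $\frac12\sum_{u\in(\Z/p^a\Z)^\times}[u](\epsilon_1G)$ lies in $M^!_0$, has rational coefficients, and is congruent to $F$ modulo $p^t$.

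So let $G\in M^!_0$. As $M$ is stable under $U$, assumption (i) gives
\[
c(F)=c(U^jF)\equiv c(U^jG)\pmod{p^t}\qquad\text{for all }j.
\]
It remains to prove that $c(U^jG)$ tends to $0$ $p$-adically. By (M1) and Lemma \ref{lem:cusps}(a), we may assume that all the forms $U^jG$ have level $\sG_1$ and are holomorphic at the multiplicative cusps. Discard from $c$ the indices that cannot occur at this level.

Since $c$ vanishes on $M$, Serre duality \cite[\S 3]{Bo2} provides a weakly holomorphic form $f$ of weight $2-k$, dual type and level $\sG_1$, which vanishes at all cusps other than $\infty$ and satisfies
\[
f=\sum c_{m,\beta}\,\qq^{-m}\,\ee_\beta^\vee+o(1)\quad\text{at }\infty.
\]
By (M2) we may choose $f$ with algebraic coefficients of bounded denominator at every cusp. Apply the residue theorem to the pairing of $f$ with $U^jG$. It expresses $c(U^jG)$ as a fixed rational linear combination of the constant terms of this pairing at the \'etale cusps. Only the polar parts of $U^jG$ contribute to these.

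Up to roots of unity there are only finitely many functions $G_\beta|_k\gamma'$. Lemma \ref{lem:cusps}(b) therefore shows that the numbers $p^{-j(n-2)}c(U^jG)$ have bounded denominators. As $n\geq 3$, the claim follows.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

In Sections \ref{sec:admissible} and \ref{sec:construction} the group $\Gamma$ is torsion-free, $\ell^b$ is as in Proposition \ref{prop:primitive}, and $c$ is a functional that vanishes on $M$.

\subsection{Admissible series}\label{sec:admissible}

Put
\[
Y=\{y\in\cC^0_s\mid dy\in(1-U)\cC^0_{s-1}\}.
\]
For $y\in Y$ write $dy=(1-U)x$. By Lemma \ref{lem:schwartz}, the chain $x$ is unique and is a cycle.

\begin{definition}
A series $h\in\Z[\D]((\qq^{1/N}))\otimes\Q$ is \emph{admissible} for $y$ if
\[
h-h(x)\in M^!_0\qquad\text{and}\qquad\Theta(y)-(1-U)h\in M.
\]
\end{definition}

An admissible series has no polar part, since $U$ is locally nilpotent on polar parts.

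\begin{lemma}\label{lem:admissible}
Every $y\in Y$ has an admissible series $h$, and $\nu(y):=c(h)$ depends only on $y$. The homomorphism $\nu\colon Y\to\Q$ vanishes on $d\cC^0_{s+1}$ and satisfies $\nu((1-U)y')=c(\Theta(y'))$ for $y'\in\cC^0_s$.
\end{lemma}

\begin{proof}
Choose $a$ such that $\widehat h(x)$ and $\widehat\Theta(y)$ have level $\sG_a$. By \eqref{eq:relations},
\begin{equation}\label{eq:holomorphic}
\widehat\Theta(y)-(1-U)\widehat h(x)=\Theta(y)-(1-U)h(x),
\end{equation}
and this function is holomorphic on $\cH$. Let $z$ be a local parameter at a cusp. By Proposition \ref{prop:primitive}(c), $\partial_{\bar z}\widehat h(x)$ is $O(|z|^{-1}\log^A(1/|z|))$ for some $A$. Its Cauchy transform is then $O(\log^{A+1}(1/|z|))$. So at each cusp, $\widehat h(x)$ is the sum of a meromorphic polar part and a function of polynomial growth in $\eta$.

We claim that these polar parts are those of a weakly holomorphic form $g$ of level $\sG_a$. By Serre duality, the obstruction is their residue pairing with the cusp forms of weight $2-k$ and dual type. For $n\geq 4$ there are no such cusp forms.

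Let $n=3$, and write $\xi F=2i\eta^k\,\overline{\partial_{\bar\tau}F}$. By Stokes' theorem, the residue pairing is a multiple of the Petersson product with $\xi\widehat h(x)$. Let $f$ be the orthogonal projection of $\xi\widehat h(x)$ to the cusp forms of weight $1/2$. This projection commutes with Hecke operators. From \eqref{eq:holomorphic} and the identity $\xi U=pU\xi$ we get
\[
\xi\widehat\Theta(y)=(1-pU)\,\xi\widehat h(x).
\]
The left side is orthogonal to cusp forms, because $\widehat\Theta(y)$ has moderate growth. Hence $f=p^jU^jf$ for all $j$. The Fourier coefficients of $f$ generate a finitely generated subgroup of $\C$, so $f=0$. This proves the claim.

Now $G=\widehat\Theta(y)-(1-U)(\widehat h(x)-g)$ is holomorphic and has moderate growth, so it lies in $M_{k,\D}(\sG_a)$. For large $j$, the series
\[
h=h(x)-g+(1+U+\dots+U^{j-1})G
\]
satisfies $\Theta(y)-(1-U)h=U^jG\in M$. Apply a $\Q$-linear projection $\C\to\Q$ to its coefficients. By (M2) the result is admissible.

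The difference $F$ of two admissible series lies in $M^!_0$ and satisfies $(1-U)F\in M$. So $c(F)=0$ by Proposition \ref{prop:classical}. Finally, $0$ is admissible for a boundary. The series $\Theta(y')$ is admissible for $(1-U)y'$, because $\Theta(y')-h(dy')=\widehat\Theta(y')-\widehat h(dy')$ lies in $M^!_0$.
\end{proof}

\subsection{Construction of the product}\label{sec:construction}

\begin{proposition}\label{prop:key}
There is an integer $\kappa_0\geq 1$, independent of $c$, such that $\kappa_0\cdot c(Z_L)=0$ in $H^{s+1}(\Gamma,\cA^\times)$.
\end{proposition}

\begin{proof}
\emph{The measure.}
The quotient of $Y$ by $(1-U)\cC^0_s+d\cC^0_{s+1}$ is $H_s(\Gamma,\overline\cS{}^0)$. By Lemma \ref{lem:finite}, it is generated by finitely many elements $y_i\in Y$. Write $dy_i=(1-U)x_i$, choose admissible series $h_i$, and let $\kappa_1$ be a common denominator of their coefficients. Then $\kappa_1\nu$ is integer-valued. By Lemma \ref{lem:schwartz} one has $Y\cap(1-U)\cC_s=(1-U)\cC^0_s$. So the rule
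\begin{equation}\label{eq:mu}
\mu\bigl(y+(1-U)w\bigr)=\kappa_1\bigl(\nu(y)+c(\Theta(w))\bigr)
\end{equation}
defines a homomorphism $Y+(1-U)\cC_s\to\Z$. The quotient of $\cC_s$ by this subgroup is an extension of $\overline\cC_s/\overline\cC{}^0_s$ by a subgroup of $\overline\cC{}^0_{s-1}$. It is therefore free, and we may extend $\mu$ to $\cC_s$.

For $a\in P_s$, the measure $\mu(a\otimes\,\cdot\,)$ is quadratic by \eqref{eq:mu}. Define a cochain
\[
J\in\Hom_\Gamma(P_s,\tM^\times),\qquad J(a)=\Pi\bigl(\mu(a\otimes\,\cdot\,)\bigr).
\]
By Proposition \ref{prop:product}(a), its image under $(\divmap,-\deg)$ is a cocycle representing
\[
\kappa_1\cdot\Bigl(\sum_{m>0}\sum_\beta c_{m,\beta}\,\sD_{m,\beta},\ c_{0,0}\,e(\cE)\Bigr).
\]
Hence $J\circ d$ represents $\kappa_1\cdot c(Z_L)$. The homomorphism $\mu\circ d$ vanishes on $\cC^0_{s+1}$ and on $(1-U)\cC_{s+1}$. By Proposition \ref{prop:product}(c), the cocycle $J\circ d$ takes values in $\Z_p^\times$, and
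\[
\log J(da)=\mu\bigl(d(a\otimes\lambda)\bigr)\qquad(a\in P_{s+1}).
\]
Here and below, $\mu$ and $\Theta$ are extended to $p$-adic completions by continuity.

We shall prove that this logarithm vanishes whenever $a$ maps to a cycle in $P_\bullet\otimes_\Gamma\Z$. The $(p-1)$-st power of the class of $J\circ d$ then pairs trivially with $H_{s+1}(\Gamma,\Z)$, so it lies in $\mathrm{Ext}(H_s(\Gamma,\Z),\Z_p^\times)$. This group has finite exponent, and the proposition follows.

\smallskip
\emph{The logarithm as a Fourier coefficient.}
All the groups in Lemma \ref{lem:schwartz} are free, so its injectivity statements persist after completion. The image of $\lambda$ in $(\overline\cS/\overline\cS{}^0)^\wedge$ is $\Gamma$-invariant. Therefore
\[
d(a\otimes\lambda)=y+(1-U)w\qquad\text{with }y\in(\cC^0_s)^\wedge,\ w\in\cC_s^\wedge.
\]
The image of $y$ in $(\overline\cC{}^0_s)^\wedge$ is a cycle. The complex $\overline\cC{}^0_\bullet$ is free with finitely generated homology, so the $s$-th homology of its completion is $H_s(\Gamma,\overline\cS{}^0)\otimes\Z_p$. After changing $w$ by an element of $(\cC^0_s)^\wedge$, we may thus write
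\begin{equation}\label{eq:decomposition}
d(a\otimes\lambda-z)=\sum_i\alpha_iy_i+(1-U)w,\qquad z\in(\cC^0_{s+1})^\wedge,\ \alpha_i\in\Z_p.
\end{equation}
Apply $d$, and separately $[u]-1$, to this equation. By \eqref{eq:lambda} and the injectivity of $1-U$,
\begin{equation}\label{eq:w}
dw=-\sum_i\alpha_ix_i,\qquad([u]-1)w=-\log(u)\cdot d(a\otimes\one_\Lambda).
\end{equation}
Put
\[
F=\Theta(w)+\sum_i\alpha_ih_i.
\]
Then \eqref{eq:mu} and \eqref{eq:decomposition} give $\log J(da)=\kappa_1\cdot c(F)$.

\smallskip
\emph{Classicality.}
It remains to check the hypotheses of Proposition \ref{prop:classical} for $F$. Applying $\Theta$ to \eqref{eq:decomposition} gives
\[
(1-U)F=-\sum_i\alpha_i\bigl(\Theta(y_i)-(1-U)h_i\bigr),
\]
which is (i). For (ii), choose $w'\in\cC_s$ and $\alpha'_i\in\Z$ congruent to $w$ and $\alpha_i$ modulo $p^t$. By \eqref{eq:w},
\[
dw'+\sum_i\alpha'_ix_i=p^tx'
\]
for some $x'\in\cC_{s-1}$. This chain is a cycle, because $\cC_{s-2}$ is torsion-free. Consider
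\[
G=\Theta(w')+\sum_i\alpha'_ih_i-p^th(x').
\]
The terms involving $R$ cancel in $\widehat\Theta(w')+\sum\alpha'_i\widehat h(x_i)-p^t\widehat h(x')$. So $G$ is the sum of this function and an element of $M^!_0$. By \eqref{eq:diamond} and Proposition \ref{prop:primitive}, $G$ belongs to $M^!$ and
\[
[u]G=\Theta([u]w')+\sum_i\alpha'_ih_i-p^th([u]x').
\]
The series $h([u]x')$ has integer coefficients, and $\Theta([u]w)=\Theta(w)$ by \eqref{eq:w}. Hence all coefficients of $[u]G-F$ lie in $p^t\kappa_1^{-1}\Z_p$. As $t$ is arbitrary, (ii) holds, and $c(F)=0$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:modular} and \ref{thm:products}}

Let $\Gamma$ be arbitrary again. Apply Proposition \ref{prop:key} to a torsion-free congruence subgroup of finite index. By corestriction, its conclusion holds for $\Gamma$, with $\kappa_0$ multiplied by the index.

Thus $\psi(Z_L)$ is annihilated by every functional that vanishes on $M$. By (M2) it lies in $M$, so it has level $\Gamma(\ell^b)\cap\Gamma_0(p)$. The groups obtained in this way from two different primes $\ell$ generate $\Gamma_0(p)$, and therefore $\psi(Z_L)\in M_{k,\D}(\Gamma_0(p))$. It is fixed by $U$ because $\sD_{p^2m,p\beta}=\sD_{m,\beta}$.

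By (M2), the group of all functionals modulo those that vanish on $M$ is finitely generated. So the group generated by the coefficients of $Z_L$ is an extension of a finitely generated group by a group killed by $\kappa_0$. Its torsion subgroup has finite exponent $\kappa$. This proves Theorem \ref{thm:modular}.

Under the hypothesis of Theorem \ref{thm:products}, every $\psi$ vanishes on $c(Z_L)=[\sD_c]$. This class is therefore torsion, hence killed by $\kappa$. Thus $\kappa\cdot\sD_c$ lifts to $H^s(\Gamma,\rM^\times)$. \qed

\subsection{Proof of Theorem \ref{thm:eisenstein}}

\begin{lemma}\label{lem:nocusp}
Let $n\geq 5$. If $F\in M_{k,\D}(\Gamma_0(p))$ is fixed by $U$ and has constant term zero at $\infty$, then $F=0$.
\end{lemma}

\begin{proof}
The form $F$ vanishes at all multiplicative cusps. By Lemma \ref{lem:cusps}(b), the absolute value of a constant term of $F=U^jF$ at an \'etale cusp lies in $p^{j(n-2)}\Sigma$, for a fixed finite set $\Sigma$ and every $j$. So $F$ is a cusp form.

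The functions $F_\beta(N\tau)$ are scalar cusp forms on $\Gamma_1(N')\cap\Gamma_0(p)$, for some $N'$ prime to $p$. They are fixed by a power of the classical operator $U_{p^2}$. Suppose that $F\neq 0$. Then $U_{p^2}$ has a root of unity as an eigenvalue on such forms. If $n$ is odd, pass to a non-zero Shimura lift of an eigenform \cite{Sh2,Ci}. In both cases we obtain a cusp form of integral weight $k'\geq 3$ on $\Gamma_1(N')\cap\Gamma_0(p)$ whose $U_p$-eigenvalue is a root of unity. But by \cite{Li} and \cite{De}, every such eigenvalue has absolute value $p^{(k'-2)/2}$ or $p^{(k'-1)/2}$. This is a contradiction.
\end{proof}

If $s$ is odd, then $2e(\cE)=0$, so every $\psi(Z_L)$ has constant term zero. By Theorem \ref{thm:modular} and Lemma \ref{lem:nocusp}, all coefficients of $Z_L$ are torsion. Since $\sD_{p^2m,p\beta}=\sD_{m,\beta}$, this proves (a) for all $m>0$.

If $s$ is even, then $2k\equiv r-s\pmod 4$ and $k>2$. Hence there is a holomorphic Eisenstein series of level $\SL_2(\Z)$ with constant term $\ee_0$. The forms of level $\Gamma_0(p)$ with constant term $\ee_0$ thus make up a non-empty affine space, which is stable under $U$. By Lemma \ref{lem:nocusp}, the operator $1-U$ is bijective on the underlying vector space. So there is a unique fixed point $E$. The same argument applies within the Eisenstein series and, by (M2), within the forms with rational coefficients. Applying Lemma \ref{lem:nocusp} to $\psi(Z_L)-\psi([\sD_{0,0}])E$ for every $\psi$ proves (b). \qed

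\subsection{Proof of Theorem \ref{thm:abundance}}

By Theorem \ref{thm:modular}, the classes $[\sD_{m,\beta}]$ generate a group of finite rank. It therefore suffices to find infinitely many linearly independent divisors $\sD_{m,\beta}$. They are detected by intersection with a compact flat.

Choose an orthogonal decomposition $V=H_1\oplus\dots\oplus H_s\oplus V_0$ in which the $H_i$ are anisotropic planes of signature $(1,1)$. It exists because, in an indefinite space of dimension at least three, the indefinite planes have infinitely many discriminants. The $H_i$ can thus be split off one at a time. If $r=s$, one chooses $H_{s-1}$ so that $H_s$ is anisotropic too.

Let $\mathcal F\subseteq X_\infty$ be the flat of those $s$-planes that are sums of negative lines in the $H_i$. By Pell's equation there is a subgroup $\Gamma_1\cong\Z^s$ of $\Gamma$ which lies in the identity component of $\prod\SO(H_{i,\R})$, preserves $\Lambda$, and acts cocompactly on $\mathcal F$. Let $\mathcal U\subseteq V_\R$ be the open cone of non-zero vectors whose components in all the $H_i$ have positive length. For $v\in\mathcal U$, the cycle $\Delta_{v,\infty}$ meets $\mathcal F$ transversally in exactly one point.

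Fix $\beta\in\D$, with $2\beta\neq 0$ if $s$ is odd. Let $v\in\beta\cap\Lambda\cap\mathcal U$ be a vector with $\Delta_{v,p}\neq\emptyset$. The last condition is automatic for $n\geq 4$, and is a non-empty $p$-adically open condition for $n=3$. A non-empty divisor $\Delta_{v,p}$ determines the line $\Q v$; see \cite[\S 2.3]{DGL} for these facts. The divisors $\Delta_{\gamma v,p}$ with $\gamma\in\Gamma_1$ are therefore distinct. They all meet a single affinoid, since $\Gamma_1$ preserves the basic affinoids attached to $\Lambda$. Adding up their multiplicities thus defines a $\Gamma_1$-invariant homomorphism $\Div(X_p)\to\Z$.

Restriction to $\Gamma_1$, followed by this homomorphism and by evaluation on the fundamental class of $\Gamma_1\backslash\mathcal F$, gives a map
\[
\pi_v\colon H^s(\Gamma,\Div(X_p))\longrightarrow\Z.
\]
Unfolding the sum over $\Gamma_1$ yields
\[
\pi_v(\sD_{m,\beta})=\sum_{v'\in\beta\cap\Q v,\ q(v')=m}\mathcal F\cap\Delta_{v',\infty}.
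\]
This vanishes unless $m/q(v)$ is a square. For $m=q(v)$ it equals $\pm(1+(-1)^s\one_\beta(-v))$, which is non-zero.

Every congruence class in $\beta\cap\Lambda$ meets the open cone $\mathcal U$. So $q(v)$ can be made exactly divisible by any given sufficiently large prime, and it takes values in infinitely many square classes. The corresponding divisors $\sD_{q(v),\beta}$ are linearly independent. \qed

\end{document}
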